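# Feedback capacity of Gaussian multiple-access channels with unequal powers

Claude

*Autonomous unpublished manuscript*

**Abstract.** The feedback sum capacity of the Gaussian multiple-access channel is known for two users and for any number of users with equal powers. We treat $K$ users with unequal powers. For every $K\ge3$ and every power vector, we determine exactly a curved, relatively open piece of the boundary of the capacity region. We give a formula that is within $0.1$ bit of the sum capacity for all $K$ and all powers. The formula is exact when each user has a sufficiently small share of the total power, and for three users under an explicit condition. At high signal-to-noise ratio (SNR), it is exact if the fourth roots of the powers satisfy the strict polygon inequality, and inexact if they strictly violate it. Our codes are linear and come from Hardy spaces of algebraic curves in the polydisc.

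## 1. Introduction

The channel is
$$Y_t=X_{1,t}+\dots+X_{K,t}+Z_t,\qquad t=1,\dots,n,$$
with $Z_t$ i.i.d. $N(0,1)$. The messages $M_i$ are independent and uniform. User $i$ sends $X_{i,t}=f_{i,t}(M_i,Y^{t-1})$ subject to $\frac1n\sum_t\mathbb E X_{i,t}^2\le P_i$, where $P_i>0$ absorbs the channel gain. Let $\mathcal C$ be the capacity region and $C_{\rm sum}$ the sum capacity. Rates are in nats. For a rate vector $\mathbf r$ we write $R=\sum_i r_i$.

### Previous results

Ozarow [1] determined $\mathcal C$ for $K=2$. Kramer [2] extended Ozarow's code to $K$ users and proved it sum-rate optimal for equal powers above a threshold. For all equal powers, Ardestanizadeh, Wigger, Kim and Javidi [3] proved it optimal among linear codes. Sula, Gastpar and Kramer [4] then proved it optimal among all codes, using dependence balance [5, 6].

For $K\ge3$ and unequal powers, the known general results are bounds:

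- Kramer's code gives an inner bound through a Riccati equation [3, Theorem 2].
- Dependence balance gives outer bounds [4, Theorem 2], in the greatest generality in Gohari and Kramer [7].
- Feedback multiplies the sum capacity by at most $2$ [8], improved to about $1.54$ in [9]. The additive gain is unbounded in $K$.

Gohari and Kramer [7] ask whether dependence balance gives capacity points for asymmetric channels. We show that it does. To our knowledge, no exact sum capacity with $K\ge 3$ and unequal powers was known, nor any additive approximation uniform in $K$ and the powers.

### New results

Define the strictly convex function $\psi$ and the region $\mathcal O$ by
$$\psi(\mathbf r)=2\sinh R-\sum_{i=1}^K\sqrt{P_i\,(1-e^{-2r_i})},\qquad \mathcal O=\{\mathbf r\ge0:\psi(\mathbf r)\le0\}.\tag{1}$$
Two points on the surface $\psi=0$ are important. Each is found by solving one scalar equation, for $a>0$ and $\nu>0$ respectively:
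$$P_i=a^2(e^{2r_i^\circ}-1),\qquad a\sum_i\sinh r_i^\circ=\sinh R^\circ;\tag{2}$$
$$P_i=\nu^2e^{2r_i^*}(e^{2r_i^*}-1),\qquad \nu\sum_i(e^{2r_i^*}-1)=2\sinh R^*.\tag{3}$$
Section 5 shows that solutions exist and that $\mathbf r^*$ is the unique maximizer of $R$ on $\mathcal O$. Put
$$U=R^*=\frac12\sum_{i=1}^K\log\frac{1+\sqrt{1+4P_i/\nu^2}}{2}.$$

**Theorem 1 (capacity region).** For all $K\ge2$ and all powers, $\mathcal C\subseteq\mathcal O$ and $\mathbf r^\circ\in\mathcal C$. The point $\mathbf r^\circ$ maximizes over $\mathcal C$ the weighted sum rate with positive weights $2\cosh R^\circ-ae^{-r_i^\circ}$. If $K\ge3$, then $\mathcal C$ and $\mathcal O$ coincide in a neighborhood of $\mathbf r^\circ$.

**Theorem 2 (universal approximation).** For all $K\ge 2$ and all powers,
$$U-0.069<R^\circ\le C_{\rm sum}\le U .$$
The total gap is therefore less than $0.1$ bit.

**Theorem 3 (exact sum capacity).** Let $K\ge3$ and $P=\sum_iP_i$.

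**(a) Many users.** For each $p>0$ there is $\delta>0$, depending only on $p$, such that $C_{\rm sum}=U$ whenever
$$P\ge p\quad\text{and}\quad\max_iP_i\le\frac{\delta P}{\log(1+P)}.$$

**(b) Three users.** If $K=3$, then $C_{\rm sum}=U$ provided that
$$e^{r_i^*}+3<e^{r_j^*}+e^{r_l^*}+(1+e^{-U})/\nu\quad\text{whenever }\{i,j,l\}=\{1,2,3\}.$$

**(c) High SNR.** Fix $p_1\ge\dots\ge p_K>0$ and let $P_i=sp_i$. For all sufficiently large $s$,
$$C_{\rm sum}=U\ \text{ if }\ p_1^{1/4}<\sum_{j\ge2}p_j^{1/4},\qquad C_{\rm sum}<U\ \text{ if }\ p_1^{1/4}>\sum_{j\ge2}p_j^{1/4}.$$

**(d) Nearly equal powers.** $C_{\rm sum}=U$ on a neighborhood of every equal-power vector.

Part (a) does not bound the ratios of the powers. For example, it applies almost surely for all large $K$ when the $P_i$ are i.i.d. and positive with finite variance.

For an instance of (b), take $e^{\mathbf r^*}=(4,5,6)$ and $\nu=14399/8880$. The channel with powers $\nu^2(240,600,1260)\approx(631,1578,3313)$ has sum capacity exactly $\log120$.

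The bound $C_{\rm sum}\le U$ can also be derived from [4, Theorem 2], using the partition into singletons. Our main contribution is achievability. All our codes are linear in the sense of [3], in the tradition of Schalkwijk and Kailath [10].

The construction draws on the use of Blaschke products in feedback coding (see [11]) and on the distinguished varieties of Agler and McCarthy [12]. Lemma 9 adapts the polynomial scattering equations of Dolan and Goddard [13], whose solutions have an electrostatic interpretation [14].

## 2. The outer bound

We give a direct proof by monotone transport, a technique familiar from [15]. It also identifies an obstruction to equality.

**Proposition 4.** $\mathcal C\subseteq\mathcal O$.

*Proof.* Fix a code and a time $t$, and condition on $Y^{t-1}$. Then $S=\sum_iX_{i,t}$ takes finitely many values and is independent of $Z_t$. Let $\Phi$ and $\varphi$ be the standard normal distribution function and density. Set
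$$F(y)=\mathbb E\,\Phi(y-S),\quad T=\Phi^{-1}\circ F,\quad G_t=T(Y_t),\quad L_t=-\log T'(Y_t).$$
Then $G_t$ is conditionally standard normal.

The function $J=\varphi\circ\Phi^{-1}$ is concave, since $J''=-1/J$. Hence
$$F'(y)=\mathbb E\,J(\Phi(y-S))\le J(F(y))=\varphi(T(y)).$$
As $T'=F'/\varphi(T)$, we get $L_t\ge0$ and $\mathbb EL_t=h(Y_t)-h(Z_t)$. Since $T(y)-y$ is bounded, Gaussian integration by parts applies and gives
$$\mathbb E[SG_t]=\mathbb E[T^{-1}(G_t)G_t]-\mathbb E[Z_tT(S+Z_t)]=\mathbb E\Big[\frac1{T'(Y_t)}-T'(Y_t)\Big]=2\,\mathbb E\sinh L_t .$$

Now remove the conditioning. Let $X_i,Y,Z,G,L$ denote the variables at an independent uniformly random time, and put $\kappa_i=\mathbb E[X_iG]$. By convexity of $\sinh$ on $[0,\infty)$,
$$\sum_i\kappa_i=2\,\mathbb E\sinh L\ge2\sinh \mathbb EL,\qquad \mathbb EL=\tfrac1nI(M_1,\dots,M_K;Y^n).\tag{4}$$
For every real $\alpha$,
$$h(G-\alpha X_i)\ge\frac1n\sum_th(G_t\mid M_i,Y^{t-1})=h(G)-\frac{I(M_i;Y^n)}n\ge h(G)-\frac{H(M_i)}n.\tag{5}$$
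Gaussians maximize entropy, so $\mathbb E(G-\alpha X_i)^2\ge e^{-2H(M_i)/n}$. Taking $\alpha=\kappa_i/P_i$ yields
$$\kappa_i^2\le P_i\big(1-e^{-2H(M_i)/n}\big).\tag{6}$$
Along reliable codes with rates tending to $\mathbf r$, Fano's inequality gives $\mathbb EL\to R$. Then (4) and (6) give $\psi(\mathbf r)\le0$. ∎

**Lemma 5.** If $\mathbf r\in\mathcal C$ has positive entries and $\psi(\mathbf r)=0$, then for every $i$,
$$e^{-r_i}\sqrt{P_i}\le1+\sum_{j\ne i}e^{-r_j}\sqrt{P_j}.$$

*Proof.* Take reliable codes with rates tending to $\mathbf r$. Subtract from $X_{i,t}$ and $Y_t$ their conditional means given $Y^{t-1}$. This preserves $G$, $L$, $\kappa_i$, the power constraints and (5).

Since $\psi(\mathbf r)=0$, both (4) and (6) are asymptotically tight:
$$\kappa_i\to\sqrt{P_i(1-e^{-2r_i})},\qquad \mathbb EL\to R,\qquad\mathbb E\sinh L\to\sinh R.$$
The function $\sinh\ell-\sinh R-(\ell-R)\cosh R$ is positive on $[0,\infty)\setminus\{R\}$ and grows like $e^\ell$. Therefore $\mathbb E|e^L-e^R|\to0$.

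The Gaussian $L^1$ Poincaré inequality [16] states that
$$\mathbb E|u(G)-\mathbb Eu(G)|\le\sqrt{\pi/2}\;\mathbb E|u'(G)|.$$
Apply it conditionally to $u(x)=T^{-1}(x)-e^Rx$. It gives $\mathbb E|Y-e^RG|\to0$.

Pass to a subsequential weak limit of $(X_1,\dots,X_K,Z,G)$. In the limit,
$$\sum_iX_i+Z=e^RG,\qquad \mathbb EX_i^2\le P_i,\qquad \mathbb E[X_iG]=\sqrt{P_i(1-e^{-2r_i})},$$
the last by uniform integrability.

Inequality (5) also survives, with $r_i$ in place of $H(M_i)/n$. Indeed, $h(V)=\log2+\mathbb E|V|-D(V\,\|\,\text{Laplace})$, the first absolute moments converge, and relative entropy is weakly lower semicontinuous. Thus
$$1-\frac{P_i(1-e^{-2r_i})}{\mathbb EX_i^2}=\min_\alpha\mathbb E(G-\alpha X_i)^2\ge e^{-2r_i},$$
which forces $\mathbb EX_i^2=P_i$.

The component of $X_i$ orthogonal to $G$ therefore has norm $e^{-r_i}\sqrt{P_i}$. That of $Z$ has norm at most $1$. These components sum to zero, and the triangle inequality finishes the proof. ∎

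## 3. From curves to codes

Call a pair $(\mathbf a,\mathbf r)$ of positive vectors **balanced** if
$$\sum_ia_i\sinh r_i=\sinh R.$$
With $P_i=a_i^2(e^{2r_i}-1)$, this is exactly the equation $\psi(\mathbf r)=0$. For a balanced pair put
$$b_i=e^{-r_i},\qquad b=e^{-R},\qquad c=\sum_ia_ib_i-b=\sum_i\frac{a_i}{b_i}-\frac1b .$$
For $z\in\mathbb C^K$ write $g=\prod_iz_i$ and $g_i=\prod_{j\ne i}z_j$. The point $\mathbf b=(b_1,\dots,b_K)$ satisfies both
$$\sum_ia_iz_i=g+c\tag{7}$$
and
$$\sum_ia_ig_i=1+cg.\tag{8}$$
Let $\mathbb D$ be the open unit disc.

**Definition.** A balanced pair is **admissible** if there are $K-1$ polynomials on $\mathbb C^K$ whose common zero set $\mathcal V$ has these properties:

1. $\mathbf b\in\mathcal V$;
2. equation (7) holds on $\mathcal V$;
3. every $z\in\mathcal V\cap\overline{\mathbb D}^K$ with $|g(z)|<1$ lies in $\mathbb D^K$.

Property 3 says that all coordinates reach the unit circle together.

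**Proposition 6.** If $(\mathbf a,\mathbf r)$ is admissible and $P_i=a_i^2(e^{2r_i}-1)$, then every rate vector componentwise at most $\mathbf r$ lies in $\mathcal C$.

*Proof.* **Step 1: a Riemann surface.** We use standard facts about analytic sets [17]. By property 3, the map $g:\mathcal V\cap\mathbb D^K\to\mathbb D$ is proper. Its fibers are compact analytic subsets of $\mathbb D^K$, hence finite.

An irreducible component through $\mathbf b$ has dimension at least one, because there are $K-1$ equations. Finiteness of the fibers makes the dimension exactly one. Its normalization is a connected Riemann surface $\Sigma$ with holomorphic functions $z_i:\Sigma\to\mathbb D$ satisfying (7), and a point $o$ with $z(o)=\mathbf b$. The map $g:\Sigma\to\mathbb D$ is proper, of some finite degree $d$.

**Step 2: commuting isometries.** For holomorphic $f$ on $\Sigma$, the function
$$m_f(\lambda)=\sum_{g(x)=\lambda}|f(x)|^2,$$
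counted with multiplicity, is subharmonic on $\mathbb D$. Its circular means increase with the radius. Let $H$ be the space of $f$ with
$$\|f\|^2=\lim_{\rho\uparrow1}\frac1{2\pi}\int_0^{2\pi}m_f(\rho e^{\mathrm i\theta})\,d\theta<\infty .$$
Subharmonicity gives $m_f(\lambda)\le\|f\|^2\frac{1+|\lambda|}{1-|\lambda|}$. Hence norm convergence implies locally uniform convergence, and $H$ is a Hilbert space.

Let $V_i$ be multiplication by $z_i$, and $V=\prod_iV_i$. Since $|g|\le|z_i|\le1$, these are commuting isometries. By (7),
$$\sum_ia_iV_i=V+cI.\tag{9}$$
The subspace $VH$ consists of the functions vanishing on the zero divisor of $g$, so it has codimension at most $d$. Thus each $W_i=(V_iH)^\perp=\ker V_i^*$ is finite-dimensional.

The sum $W=W_1+\dots+W_K$ is direct. To see this, multiply (9) on the left by $V^*$:
$$\sum_ia_i\prod_{j\ne i}V_j^*=I+cV^*.$$
The $i$-th summand vanishes on $W_j$ for $j\ne i$, and $V^*$ vanishes on every $W_j$. So the $i$-th summand is the identity on $W_i$, which proves directness.

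**Step 3: a time axis.** Let $H^{(m)}$ be the closed subspace of functions vanishing to order at least $m$ at $o$. Then $(V_i-b_i)H^{(m)}\subseteq H^{(m+1)}$. Each quotient $H^{(m)}/H^{(m+1)}$ has complex dimension at most one. Infinitely many are nonzero, because $H$ contains all powers of $g-b$.

Regard $H$ as a real Hilbert space. Delete repetitions from the chain and insert one real subspace in each remaining step. We obtain $H=H_1\supset H_2\supset\cdots$, each of real codimension one in its predecessor, with
$$(V_i-b_i)H_t\subseteq H_{t+1}.$$
Let $e_t$ be a unit vector in $H_t\ominus H_{t+1}$. Then
$$\langle e_t,V_if\rangle=b_i\langle e_t,f\rangle\qquad(f\in H_t).\tag{10}$$
Since $b_i\ne0$, the map $V_i$ sends $H_s\setminus H_{s+1}$ into itself. Hence $V_iH\cap H_t=V_iH_t$, and
$$W_i+\operatorname{span}(e_1,\dots,e_{t-1})=(V_iH_t)^\perp.\tag{11}$$

**Step 4: a Gaussian feedback system.** Define the vectors
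$$Y_t=e_t/b,\qquad Z_t=Ve_t,\qquad X_{i,t}=a_i\,(e_t/b_i-V_ie_t).$$
Identify vectors of $H$ with centered jointly Gaussian variables whose covariances are their inner products. Let $\Theta_i$ be the standard Gaussian vector given by an orthonormal basis of $W_i$, and put $d_i=\dim_{\mathbb R}W_i$. We have the following facts.

- The $Z_t$ are orthonormal and orthogonal to $W$. So they are i.i.d. $N(0,1)$ and independent of $\Theta=(\Theta_1,\dots,\Theta_K)$.
- By (9) and the definition of $c$, $\sum_iX_{i,t}+Z_t=Y_t$.
- By (10), $X_{i,t}\perp V_iH_t$. By (11), $X_{i,t}$ is therefore a linear function of $(\Theta_i,Y^{t-1})$.
- By (10), $\mathbb EX_{i,t}^2=a_i^2(b_i^{-2}-1)=P_i$.

Moreover, $e_t=(b_i/a_i)X_{i,t}+b_iV_ie_t$ is the orthogonal decomposition of $e_t$ along (11) and its complement. Thus $\operatorname{Var}(Y_t\mid\Theta_i,Y^{t-1})=b_i^2\operatorname{Var}Y_t$. The $Y_t$ are independent, so $I(\Theta_i;Y^n)=nr_i$.

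Consequently, the error covariance of the optimal linear estimate of $\Theta_i$ from $Y^n$ has eigenvalues $\sigma_{i,1}^2,\dots,\sigma_{i,d_i}^2$ with
$$\prod_j\sigma_{i,j}=e^{-nr_i}.$$

**Step 5: independent messages.** The $\Theta_i$ are correlated, and we now replace them with independent message points. In the eigenbasis just described, user $i$ uses the points whose $j$-th coordinate lies in $n\sigma_{i,j}\mathbb Z\cap[0,1]$. There are at least $n^{-d_i}e^{nr_i}$ of them. Keep the same linear encoders and estimators.

Every input and every coordinate of an estimation error has the form $u^{\mathsf T}\Theta+v^{\mathsf T}Z^n$, with deterministic $u,v$. The covariance $\Gamma$ of the Gaussian vector $\Theta$ is nonsingular, because the sum $W$ is direct. Every tuple $\theta$ of message points has $|\theta|^2\le\sum_i d_i$. Hence there is $C\ge1$, independent of $n$ and $\theta$, such that
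$$(u^{\mathsf T}\theta)^2\le C\,u^{\mathsf T}\Gamma u\qquad\text{for all }u.$$
So for every message tuple, the mean squared error in coordinate $(i,j)$ is at most $C\sigma_{i,j}^2$. By Chebyshev's inequality, rounding to the grid fails with probability $O(n^{-2})$.

For the input $X_{i,t}$, the quantity $u^{\mathsf T}\Gamma u$ is the squared norm of its projection onto $W$. Both $(e_t)$ and $(V_ie_t)$ are orthonormal and $\dim W<\infty$. Bessel's inequality therefore shows that these quantities are summable in $t$. The energy of user $i$ is at most $nP_i+O(1)$, and appending $O(1)$ silent channel uses meets the power constraint.

All these estimates hold for every message tuple, so subsets of the grids achieve the smaller rates. ∎

## 4. Constructing the curves

### Equal and nearly equal coefficients

For a polynomial $q$ of formal degree $m$, put $q^*(\lambda)=\lambda^m\overline{q(1/\bar\lambda)}$. We use the Schur–Cohn recursion [18]: if $q$ is monic of positive degree with all zeros in $\mathbb D$, then $q=\lambda\tilde q+q(0)\tilde q^*$, where $\tilde q$ is monic of degree one less and also has all zeros in $\mathbb D$.

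Let $p_z(\lambda)=\prod_i(\lambda+z_i)$. Applying the recursion to $p_{\mathbf b}$, once for $K\ge2$ and twice for $K\ge3$, gives real polynomials with
$$p_{\mathbf b}=\lambda Q_1+bQ_1^*,\qquad Q_1=\lambda Q_2+\gamma_1Q_2^*,\qquad \gamma_j=Q_j(0)\in(-1,1).$$

**Lemma 7.** Let $(\mathbf a,\mathbf r)$ be balanced.

(i) If $K\ge2$ and all $a_i$ are equal, the pair is admissible.

(ii) If $K\ge3$, the pair is admissible provided that, for some $\alpha>0$, the numbers $\varepsilon_i=1-a_i/\alpha$ satisfy
$$4\max_i|\varepsilon_i|+2\cosh\frac R2\,\Big(\sum_i\frac{\varepsilon_i^2b_i}{a_i}\Big)^{1/2}<(1-\gamma_1)(1-|\gamma_2|).\tag{12}$$

*Proof.* For $z\in\overline{\mathbb D}^K$ with $|g|<1$, consider the monic polynomial of degree $K-1$
$$N_z=\frac{p_z-g\,p_z^*}{\lambda(1-|g|^2)}.$$
We have $N_{\mathbf b}=Q_1$. If $|z_i|=1$, then $-z_i$ is a zero of $p_z$ and of $p_z^*$, hence of $N_z$. So property 3 follows if $N_z$ has no zero on the unit circle.

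The constant coefficient of $N_z$ is $\sum_i\eta_i(z)$, and its coefficient of $\lambda^{K-2}$ is $\sum_i\xi_i(z)$, where
$$\eta_i=\frac{g_i-g\bar z_i}{1-|g|^2},\qquad\xi_i=\frac{z_i-g\bar g_i}{1-|g|^2}=z_i-g\bar\eta_i .$$
If $|z_i|=e^{-x_i}$, then $|\eta_i|=\sinh x_i/\sinh\sum_jx_j$. By superadditivity of $\sinh$ and continuity,
$$\sum_i|\eta_i|\le1,\qquad\gamma_1=\sum_i\eta_i(\mathbf b)=\frac{\sum_i\sinh r_i}{\sinh R}.\tag{13}$$

(i) Define $\mathcal V$ by the identity $p_z=\lambda Q_1+gQ_1^*$. The leading and constant coefficients agree automatically, so this is $K-1$ equations, and $\mathbf b$ satisfies them.

Comparing coefficients of $\lambda^{K-1}$ gives $\sum_iz_i=\gamma_1g+\text{const}$. By balance and (13), $a_i=1/\gamma_1$. Evaluating the constant at $\mathbf b$ then gives (7). Finally, $N_z=Q_1$ on $\mathcal V$, which gives property 3.

(ii) The polynomials $Q_2,Q_2^*$ are linearly independent, since $|\gamma_2|<1$. Define $\mathcal V$ by (7), (8) and
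$$\frac{p_z-\lambda Q_1-gQ_1^*}{\lambda}\in\operatorname{span}_{\mathbb C}(Q_2,Q_2^*).\tag{14}$$
The left side has degree at most $K-2$, so (14) is $K-3$ polynomial equations in $z$. There are $K-1$ equations in total, and $\mathbf b$ satisfies them.

Let $z\in\mathcal V\cap\overline{\mathbb D}^K$ with $|g|<1$. By (14), there are $x,y\in\mathbb C$ with
$$N_z=Q_1+xQ_2+yQ_2^*=(\lambda+x)Q_2+(\gamma_1+y)Q_2^*.$$
On the unit circle $|Q_2|=|Q_2^*|\ne0$. It therefore suffices to show that $|x|+|y|<1-\gamma_1$.

Equations (7) and (8) give $\sum_ia_i\eta_i=1$ and $\sum_ia_i\xi_i=c$, both at $z$ and at $\mathbf b$. Comparing coefficients in $N_z-Q_1$, we get
$$\delta_0:=\gamma_2x+y=\sum_i\varepsilon_i\big(\eta_i(z)-\eta_i(\mathbf b)\big),$$
$$\delta_1:=x+\gamma_2y=\sum_i\varepsilon_i\big(\xi_i(z)-\xi_i(\mathbf b)\big).$$
By (13) and $\xi_i=z_i-g\bar\eta_i$,
$$(1-|\gamma_2|)(|x|+|y|)\le|\delta_0|+|\delta_1|\le4\max_i|\varepsilon_i|+\Big|\sum_i\varepsilon_i(z_i-b_i)\Big|.$$
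By (7) and $|z_i|\le1$,
$$\sum_i\frac{a_i}{b_i}|z_i-b_i|^2\le\sum_ia_i\Big(\frac1{b_i}+b_i\Big)-2\operatorname{Re}(g+c)\le\frac1b+b+2=4\cosh^2\frac R2.$$
Cauchy–Schwarz and (12) now give $|x|+|y|<1-\gamma_1$. ∎

### Three users

**Lemma 8.** A balanced pair with $K=3$ is admissible if $a_i+c<1+a_j+a_l$ whenever $\{i,j,l\}=\{1,2,3\}$.

*Proof.* Let $\sigma=a_1+a_2+a_3$. The hypothesis says that $y_i:=1-c+\sigma-2a_i>0$. Put $q_i=a_i\sinh r_i$. Balance gives
$$c=\sum_iq_i(\coth r_i-\coth R)>0,\qquad\sigma-1-c=\sum_iq_i\Big(\tanh\frac R2-\tanh\frac{r_i}2\Big)>0.$$

Define $\mathcal V$ by (7) and (8). These equations read
$$z_3(z_1z_2-a_3)=a_1z_1+a_2z_2-c,\qquad z_3(a_1z_2+a_2z_1-cz_1z_2)=1-a_3z_1z_2 .$$
For $z_1\ne0$, put $x=(z_1+1/z_1)/2$. Eliminating $z_3$ gives
$$A(z_1)z_2^2+B(x)z_2+A(1/z_1)=0,\tag{15}$$
where
$$A(u)=a_3u-a_2c+a_1a_2/u,\qquad B(x)=a_1^2+a_2^2+c^2-a_3^2-1-2a_1cx.$$
The expression $\Delta(x)=4A(z_1)A(1/z_1)-B(x)^2$ is a real polynomial of degree at most two in $x$. Factoring gives
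$$\Delta(1)=(y_1+2c)\,y_2\,y_3\,(\sigma-1-c)>0,$$
$$\Delta(-1)=y_1(y_2+2c)(y_3+2c)(\sigma-1+c)>0.$$
At $z_1=b_1$, equation (15) has real coefficients and the real root $b_2$. Thus $\Delta(\cosh r_1)\le0$, where $\cosh r_1>1$.

If $\Delta$ is concave, the endpoint values make it positive on $[-1,1]$. If it is convex, then $\Delta(\cosh r_1)<\Delta(1)$ forces $\Delta(x)\ge\Delta(1)$ for $x\le1$. In both cases $\Delta>0$ on $[-1,1]$.

For $|z_1|=1$ we have $A(1/z_1)=\overline{A(z_1)}$. The roots of (15) are then $(-B\pm\mathrm i\sqrt\Delta)/(2A)$, and both have modulus one. By symmetry, if one coordinate of a point of $\mathcal V$ has modulus one, then all do. This proves property 3. ∎

### Large rates

**Lemma 9.** Fix $K\ge3$. Consider a sequence of balanced pairs with $\min_ir_i\to\infty$, such that each $a_i/\sum_ja_j$ converges to a limit in $(0,\frac12)$. All but finitely many of these pairs are admissible.

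*Proof.* Put $\sigma=\sum_ja_j$. For a small fixed $s_0>0$ and all late terms of the sequence, there are weights $s_{ij}=s_{ji}\ge s_0$ with $\sum_{j\ne i}s_{ij}=a_i/\sigma$.

To construct them, form a circle from consecutive arcs of lengths $a_i/\sigma-(K-1)s_0$. Each arc is shorter than half the circle. Let $s_{ij}-s_0$ be the length of the set of points in arc $i$ whose antipodes lie in arc $j$.

For $1\le m\le K-1$ define
$$h_m(z)=\sum_{|S|=m}\Big(\sum_{i\in S,\,j\notin S}s_{ij}\Big)\prod_{i\in S}z_i,\qquad\beta_m=\frac{h_m(\mathbf b)-b\,h_{K-m}(\mathbf b)}{1-b^2}.$$
Let $\mathcal V$ be given by the equations $h_m=\beta_m+\beta_{K-m}g$. It contains $\mathbf b$. Since $\beta_1=c/\sigma$ and $\beta_{K-1}=1/\sigma$, the first equation is (7). All $\beta_m$ are real and tend to zero.

In generating-function form, the equations are
$$\lambda\sum_{i<j}s_{ij}(z_i+z_j)\prod_{l\ne i,j}(\lambda+z_l)=D(\lambda,z):=\sum_{m=1}^{K-1}(\beta_m+\beta_{K-m}g)\lambda^{K-m}.\tag{16}$$

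Suppose property 3 fails infinitely often. After relabeling and passing to a subsequence, there are points $z\in\mathcal V\cap\overline{\mathbb D}^K$ with $|z_1|=1$ and $|g|<1$, such that $z\to z^\infty$ and the weights converge. In the limit, (16) gives
$$\sum_{i<j}\frac{s_{ij}(z_i^\infty+z_j^\infty)}{(\lambda+z_i^\infty)(\lambda+z_j^\infty)}\equiv0 .$$
If another coordinate equaled $z_1^\infty$, the left side would have a double pole at $-z_1^\infty$. Its coefficient would be $2z_1^\infty$ times a positive sum of weights. Hence $z_j^\infty\ne z_1^\infty$ for $j\ne1$.

Setting $\lambda=-z_1$ in (16) gives
$$\sum_{j\ne1}s_{1j}\frac{z_1+z_j}{z_1-z_j}=\omega(z):=\frac{D(-z_1,z)}{z_1\prod_{j\ne1}(z_j-z_1)}.$$
The $j$-th fraction on the left has real part $(1-|z_j|^2)/|z_1-z_j|^2$. Therefore
$$\operatorname{Re}\omega(z)\ge\frac{s_0}4\sum_j(1-|z_j|).\tag{17}$$
On a fixed ball around $z^\infty$, the functions $\omega$ and their gradients tend uniformly to zero. By (17), all coordinates of $z^\infty$ have modulus one.

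When $\lambda$ and all coordinates have modulus one, $\overline D=D/(g\lambda^K)$. Substituting this shows that $\omega$ is purely imaginary on the torus. Compare $z$ with the torus point $(z_j/|z_j|)_j$, which also tends to $z^\infty$. We get
$$\operatorname{Re}\omega(z)\le o(1)\sum_j(1-|z_j|).$$
The sum is positive because $|g|<1$. This contradicts (17). ∎

### Many users

**Lemma 10.** Let $(\mathbf a,\mathbf r)$ be balanced, and partition the users into groups $A$. Put
$$R_A=\sum_{i\in A}r_i,\qquad a_A=\frac{\sum_{i\in A}a_i\sinh r_i}{\sinh R_A}.$$
Suppose the balanced pair $(a_A,R_A)_A$ is admissible, and so is each balanced pair $(a_i/a_A,r_i)_{i\in A}$. Then $(\mathbf a,\mathbf r)$ is admissible.

*Proof.* Impose each group's equations on its own coordinates, and the top-level equations on the products $z_A=\prod_{i\in A}z_i$. This gives $K-1$ equations, all satisfied by $\mathbf b$. On their zero set,
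$$\sum_ia_iz_i=\sum_Aa_Az_A+\text{const}=g+\text{const},$$
and evaluation at $\mathbf b$ identifies the last constant as $c$.

Let $z$ lie in this zero set and in $\overline{\mathbb D}^K$, with $|g|<1$. Property 3 at the top level gives $|z_A|<1$ for every $A$. Property 3 within the groups then gives $|z_i|<1$ for every $i$. ∎

**Lemma 11.** For each $\rho\in(0,1]$ there is $\delta>0$ such that every balanced pair with
$$a_i=\nu e^{r_i}\ \text{ for some }\nu,\qquad R\ge\rho,\qquad\max_ir_i\le\delta$$
is admissible, whatever the number of users.

*Proof.* First suppose $R\le6$. If no $\delta$ works in this range, there is a sequence of inadmissible pairs with $\max_ir_i\to0$ and $R\to R_\infty\in[\rho,6]$. In particular, $K\to\infty$.

Apply Lemma 7(ii) with $\alpha=\nu$, so that $\varepsilon_i=1-e^{r_i}$. Balance gives $\nu\to\sinh R_\infty/R_\infty$, and $\sum_i\varepsilon_i^2=O(\max_ir_i)$. So the left side of (12) tends to zero.

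For the right side, locally uniformly on $\mathbb D$,
$$f_0:=\frac{p_{\mathbf b}}{p_{\mathbf b}^*}=\prod_i\frac{\lambda+b_i}{1+b_i\lambda}\longrightarrow\exp\Big(-R_\infty\frac{1-\lambda}{1+\lambda}\Big).$$
The functions $f_j=Q_j/Q_j^*$ satisfy $f_j(0)=\gamma_j$ and the Schur recursion
$$f_{j+1}=\frac{f_j-f_j(0)}{\lambda\,(1-f_j(0)f_j)}.$$
The limit of $f_0$ is a non-rational self-map of $\mathbb D$. By the Schwarz lemma, its first two Schur iterates are too. Hence $\gamma_1$ and $\gamma_2$ converge to limits in $(-1,1)$. So (12) eventually holds, a contradiction.

Fix a $\delta\le1/30$ that works for $R\le6$, and use induction on $K$. If $R>6$, form three groups by repeatedly assigning a user to the group of least total rate. The $R_A$ then differ by at most $\delta$, and each exceeds $3/2$. Each group, with coefficients $a_i/a_A$, is admissible by induction.

It remains to check the top level. We have
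$$1\le\frac{a_A}{\nu R_A/\sinh R_A}\le e^{2\delta},$$
and $\log(\sinh x/x)$ is $1$-Lipschitz. Thus $\max_A a_A/\min_A a_A\le e^{3\delta}<9/8$, which gives $2\max_A a_A<\frac34\sum_Aa_A$.

Since $e^{-R_A}<1/4$, the top-level constant satisfies $c<\frac14\sum_Aa_A$. Hence $2\max_A a_A+c<\sum_Aa_A$, and Lemma 8 applies. Lemma 10 completes the induction. ∎

## 5. Proofs of the theorems

If $(\mathbf a,\mathbf r)$ is balanced and $P_i=a_i^2(e^{2r_i}-1)$, then
$$\partial_i\psi(\mathbf r)=2\cosh R-a_ie^{-r_i}.\tag{18}$$

In (2), the ratio $a\sum_i\sinh r_i^\circ/\sinh R^\circ$ is at most $1$ at $a=1$ and tends to infinity with $a$. So a solution exists, and it satisfies
$$a\le\frac{\sinh R^\circ}{R^\circ}\le\cosh R^\circ.\tag{19}$$

In (3), the ratio $\nu\sum_i(e^{2r_i^*}-1)/(2\sinh R^*)$ tends to $0$ as $\nu\to0$ and to $\infty$ as $\nu\to\infty$. So a solution exists. It is the balanced pair with
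$$a_i=\nu e^{r_i^*},\tag{20}$$
and $\nu\le\sinh R^*/R^*$. By (18), the gradient of $\psi$ there is a positive multiple of $(1,\dots,1)$.

Strict convexity makes $\mathbf r^*$ the unique maximizer of $R$ on $\mathcal O$. In particular, $\nu$ is unique and depends continuously on the powers. Since $\mathcal C\subseteq\mathcal O$ is compact,
$$C_{\rm sum}\le U,\quad\text{with equality if and only if }\mathbf r^*\in\mathcal C.\tag{21}$$

### Proof of Theorem 1

The inclusion is Proposition 4. Lemma 7(i) and Proposition 6 give $\mathbf r^\circ\in\mathcal C$. The weighted sum-rate statement follows from (18), (19) and convexity of $\psi$.

Let $K\ge3$. For $\mathbf r$ near $\mathbf r^\circ$ with $\psi(\mathbf r)=0$, put $a_i=\sqrt{P_i/(e^{2r_i}-1)}$ and $\alpha=a$. At $\mathbf r^\circ$ the left side of (12) is zero and the right side is positive. By continuity, (12) holds nearby, so these pairs are admissible.

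Because $\nabla\psi(\mathbf r^\circ)$ has positive entries, every point of $\mathcal O$ close enough to $\mathbf r^\circ$ is dominated by one of these boundary points. Proposition 6 places it in $\mathcal C$. ∎

### Proof of Theorem 2

We first show that for all $x>0$ and $r\ge0$,
$$\sqrt{(e^{2x}-1)(1-e^{-2r})}\le\frac{169}{160}\cdot2\sinh x+\frac34(r-x).\tag{22}$$
Put $y=e^x$, $D=2\sinh x$ and $d=r-x$. The left side equals
$$\sqrt{D\big(D+(1-e^{-2d})/y\big)}.$$

If $d\ge0$, this is at most $\sqrt{D(D+2d)}$. By AM–GM,
$$\sqrt{D(D+2d)}\le\frac23D+\frac38(D+2d)=\frac{25}{24}D+\frac34d,$$
which proves (22) in this case.

If $d<0$, put $v=e^{-2d}>1$. By AM–GM the left side is at most $D-(v-1)/(2y)$. It suffices to show
$$\frac38\log v-\frac{v-1}{2y}\le\frac9{160}D.$$
Let $w=3y/4$. If $w\le1$, the left side is nonpositive. Otherwise it is maximized at $v=w$, where it equals
$$\frac38\Big(\log w-1+\frac1w\Big)\le\frac3{40}\Big(w-\frac1w\Big)\le\frac9{160}D.$$
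For the first inequality, consider $\frac15(w-1/w)-\log w+1-1/w$. Its derivative is $(w-2)(w-3)/(5w^2)$, and its values at $1$ and $3$ are $0$ and $6/5-\log3>0$. So it is nonnegative on $[1,\infty)$. This proves (22).

Let $\tau=U-R^\circ\ge0$, and write $R$ for $R^\circ$. Apply (22) with $x=r_i^\circ$ and $r=r_i^*$, multiply by $a$, and sum over $i$:
$$2\sinh(R+\tau)\le\frac{169}{160}\cdot2\sinh R+\frac34a\tau.$$
Divide by $2\sinh R$ and use (19). We obtain
$$\frac{\tau^2}2+\Big(\coth R-\frac3{8R}\Big)\tau\le\frac9{160}.$$

The bracket exceeds $0.79$. For $R\ge2$ it is at least $13/16$. For $R\le2$, the function
$$\frac{R\coth R-1}{R^2}=\sum_{m\ge1}\frac2{R^2+\pi^2m^2}$$
is decreasing and is at least $1/4$ at $R=2$. So the bracket is at least $\frac5{8R}+\frac R4\ge\sqrt{5/8}>0.79$.

Finally, $0.069^2/2+0.79\cdot0.069>9/160$, so $\tau<0.069<0.1\log2$. Theorem 1 gives $R^\circ\le C_{\rm sum}\le U$. ∎

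### Proof of Theorem 3

By (21) and Proposition 6, $C_{\rm sum}=U$ whenever the pair (20) is admissible. Write $\chi(r)=e^{2r}(e^{2r}-1)$, so that $P_i=\nu^2\chi(r_i^*)$. The sum capacity without feedback gives $U\ge\frac12\log(1+P)$.

**(a)** By (1) and Cauchy–Schwarz, $2\sinh U\le\sum_i\sqrt{2P_ir_i^*}\le\sqrt{2PU}$. Hence
$$P\ge\frac{2\sinh^2U}{U}\ge e^U-1.$$
Since $\chi(r)/r$ is increasing, $P_j/r_j^*$ is largest for the strongest user. It follows that
$$\max_ir_i^*\le U\,\frac{\max_iP_i}P\le\log(1+P)\,\frac{\max_iP_i}P\le\delta.$$
Apply Lemma 11 with $\rho=\min\{1,\frac12\log(1+p)\}$.

**(b)** Here $c=3\nu-e^{-U}$, so the hypothesis is that of Lemma 8.

**(c)** As $s\to\infty$ we have $U\to\infty$, while $\chi(r_i^*)/\chi(r_j^*)=p_i/p_j$. Hence every $r_i^*\to\infty$, and
$$\frac{a_i}{a_j}=e^{r_i^*-r_j^*}\to\Big(\frac{p_i}{p_j}\Big)^{1/4}.$$
Under the strict polygon inequality, Lemma 9 applies.

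Now suppose the inequality is strictly reversed. Balance forces every $a_i\to\infty$, and $e^{-r_i^*}\sqrt{P_i}=a_i(1+o(1))$. So the conclusion of Lemma 5 fails at $\mathbf r^*$ for $i=1$ and large $s$. Thus $\mathbf r^*\notin\mathcal C$, and (21) gives $C_{\rm sum}<U$.

**(d)** At equal powers, the $a_i$ in (20) are equal. By continuity, (12) holds for all nearby power vectors. ∎

## 6. What remains open

We have not determined the whole capacity region. Nor have we found the exact sum capacity when one user dominates. Theorem 3(c) shows that $U$ is then not the answer at high SNR, although Theorem 2 places it within $0.1$ bit.

The constant in Theorem 3(a) and the SNR threshold in 3(c) come from compactness arguments. For a given channel, Lemmas 7, 8 and 10 give explicit sufficient tests for $C_{\rm sum}=U$. Whether linear codes achieve all of $\mathcal C$ for $K\ge3$ remains open.
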